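\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\FF}{\mathcal F}
\newcommand{\EE}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\newcommand{\II}{\mathcal I}
\newcommand{\LL}{\mathcal L}
\newcommand{\JJ}{\mathcal J}
\newcommand{\SSS}{\mathcal S}
\newcommand{\CCC}{\mathcal C}
\newcommand{\CC}{\mathbb C}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}
\sloppy
\title[A criterion for the Newman--Shapiro property]
{A necessary and sufficient condition in the Newman--Shapiro problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the entire functions $F$ of one variable whose polynomial (or exponential) multiples are dense among all multiples of $F$ in the Fock space. The codimension of their closed span is always $0$, $1$ or $\infty$. We give a criterion for each value and show that the value $1$ occurs. In any number of variables, approximation with a fixed polynomial loss in the weight is possible if and only if two plurisubharmonic envelopes coincide. This is the case for every $F$ of subcritical type.
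\end{abstract}

\maketitle

\section{Introduction and the main results}

Let $\EE$ and $\PP$ be the spaces of entire functions and of polynomials on $\CC^n$, let $m$ be Lebesgue measure, and put $d\nu=e^{-\pi|z|^2}dm$. For real $s$ set
$$
\|H\|_s^2=\int_{\CC^n}|H(z)|^2(2+|z|)^{2s}\,d\nu(z),\qquad \|H\|=\|H\|_0.
$$
The Fock space is $\FF=\{H\in\EE:\|H\|<\infty\}$. Its subspace $\FF_0$ consists of the functions with $\|H\|_s<\infty$ for all $s$. A non-zero $F\in\FF_0$ determines two closed subspaces of $\FF$ and a number, which we call the \emph{defect} of $F$:
$$
[F]=\overline{\PP F},\qquad \II_F=\EE F\cap\FF,\qquad d(F)=\dim\bigl(\II_F\ominus[F]\bigr).
$$

Newman and Shapiro \cite{NS} asked in 1966 whether $d(F)=0$ as soon as all exponential multiples of $F$ lie in $\FF$. For such $F$ the exponential multiples span $[F]$. The equality $d(F)=0$ then means that the adjoint of multiplication by $F$ is the differential operator $F^*(d/dz)$, or, equivalently, that the kernel of this operator is spanned by the exponential polynomials it contains (see \cite{NS} and \cite[Theorem 1.1, Lemma 4.1]{BB}).

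Newman and Shapiro verified this for exponential polynomials $F$. The later results we know of concern $n=1$. Borichev \cite{Bor} found $F\in\FF_0$ with $d(F)>0$. Belov and Borichev \cite{BB} answered the original question in the negative. They also proved that $d(F)=0$ under regularity assumptions on the zeros, and for $F$ of small type with respect to order $2$. Hou and Zhao \cite{HZ} recently reached every type below the critical value $\pi/2$, and gave a function of type $\pi/2$ with $d(F)=0$. These results leave open which functions have the Newman--Shapiro property, how large the defect can be, and what happens for $n>1$.

We first answer the first two questions for $n=1$, with no assumptions on the growth or the zeros of $F$. Throughout the paper $F\in\FF_0$, $\|F\|=1$, and
$$
\phi(z)=\frac\pi2|z|^2-\log|F(z)|\ge0 .
$$
Let $\omega(a,\cdot,\Omega)$ denote harmonic measure. Consider two conditions.

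\medskip\noindent
{\bf (A)} \emph{There are a domain $\Omega\subset\CC$ and a point $a\in\Omega$ such that}
\begin{itemize}
\item[(A1)] $\omega\bigl(a,\partial D(0,R),\Omega\cap D(0,R)\bigr)=o(1/\log R)$ as $R\to\infty$;
\item[(A2)] $\int_{\partial\Omega}\phi\,d\omega(a,\cdot,\Omega)<\infty$;
\item[(A3)] some subharmonic function $k$ on $\CC$ with $0\le k\le\phi$ vanishes outside $\Omega$ and is positive at $a$.
\end{itemize}

\medskip\noindent
{\bf (B)} \emph{There is a non-zero function $H=FG\in\II_F$ such that}
\begin{itemize}
\item[(B1)] the only entire multiples of $H$ in $\FF$ are the constant ones;
\item[(B2)] $\int_\CC(z-\lambda)^{-j}|H(z)|^2\,d\nu(z)=0$ whenever $\lambda$ is a zero of $G$ of multiplicity at least $j\ge1$.
\end{itemize}

\begin{theorem}\label{T1}
Let $n=1$. Then
$$
d(F)=\begin{cases}
\infty&\text{if {\rm(A)} holds},\\
1&\text{if {\rm(B)} holds and {\rm(A)} does not},\\
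0&\text{otherwise}.
\end{cases}
$$
In the second case $\II_F=[F]\oplus\CC H$.
\end{theorem}

Thus $F$ has the Newman--Shapiro property if and only if neither (A) nor (B) holds.

Condition (A) asks for the convergence of a logarithmic integral, as in the Bernstein approximation problem. Requirement (A1) is mild: it holds whenever $\CC\setminus\Omega$ contains an unbounded continuum. For example, let $\Omega$ be an angle of opening $\gamma>\pi/2$. Then (A) holds if $\phi(z)(1+|z|)^{-1-\pi/\gamma}$ is integrable over the sides of $\Omega$ and $\phi(z)\ge c|z|^2-C$, $c>0$, in a right angle inside $\Omega$. The counterexample of \cite{BB} is of this kind, so its defect is infinite.

Condition (B) says that the zero set of $F$ extends to a maximal zero set, and that the added points are equilibrium points of the field generated by the charge $|H|^2d\nu$. This is a second and independent cause of failure.

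\begin{theorem}\label{T2}
Let $n=1$ and $1<\alpha<2$. There is $F$ such that $hF\in\FF$ for all entire $h$ of order at most $\alpha$, and $d(F)=1$.
\end{theorem}

However, (B) can hold only if the zero set of $F$ is already almost maximal.

\begin{theorem}\label{T3}
The function $G$ in condition {\rm(B)} has zero type with respect to order $2$. Consequently, if no sequence of zero area density completes the zeros of $F$ to a uniqueness set for $\FF$, then $d(F)=0$ if and only if {\rm(A)} fails.
\end{theorem}

Now let $n\ge1$ be arbitrary. Put $\ell(z)=\log(2+|z|)$, and let $\LL$ be the cone of plurisubharmonic functions $u$ on $\CC^n$ such that $u\le C\ell$ for some $C=C(u)$. Define
$$
U=\sup\{u\text{ plurisubharmonic}:u\le\phi\},\qquad V=\sup\{u\in\LL:u\le\phi\}.
$$
We will see that for $n=1$ condition (A) means exactly that $U\ne V$.

\begin{theorem}\label{T4}
For every $n\ge1$ the following statements are equivalent:
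\begin{enumerate}
\item $U=V$;
\item for every real $s$, each $H\in\EE F$ with $\|H\|_{s+n+2}<\infty$ is a limit of polynomial multiples of $F$ in the norm $\|\cdot\|_s$;
\item $\EE F\cap\FF_0\subset[F]$;
\item $[F]\cap\FF_0$ has finite codimension in $\EE F\cap\FF_0$.
\end{enumerate}
In particular, $d(F)=0$ if and only if $U=V$ and $\II_F\cap\FF_0$ is dense in $\II_F$.
\end{theorem}

This solves the Newman--Shapiro problem in every dimension for the space $\FF_0$, which is the Bargmann image of the Schwartz class. The last density condition depends only on the divisor of $F$. For $n>1$ we do not characterize it.

\begin{corollary}\label{C5}
Let $n\ge1$ and $\limsup_{|z|\to\infty}|z|^{-2}\log|F(z)|<\pi/2$. Then statements {\rm(1)--(4)} hold.
\end{corollary}

For $n=1$, this corollary and Theorems~\ref{T1} and \ref{T3} contain the theorem of Hou and Zhao. Finally, we describe $[F]$ when approximation fails. Set
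$$
\SSS_F=\{FG\in\II_F:\ \log|G|\le V+C\text{ for some constant }C\}.
$$

\begin{theorem}\label{T6}
The space $\SSS_F$ is closed and contains $[F]$. Every $H\in\SSS_F$ with $\|H\|_{n+2}<\infty$ belongs to $[F]$. If $n=1$, then $\|H\|_1<\infty$ suffices, and $\dim(\SSS_F\ominus[F])\le1$.
\end{theorem}

Thus $V$ plays the role that the Hall--Mergelyan majorant \cite[Chapter VI]{Koo} plays on the real line. One-dimensional defects are familiar from the domain of multiplication by $z$ in de Branges spaces \cite{dB} and from spectral synthesis for exponentials \cite{BBB}.

Let us indicate the sources of our methods. Approximation by means of the $\bar\partial$-equation with weights of logarithmic growth is due to Taylor \cite{Tay}; see also Sibony \cite{Sib}. Our weight $\phi$ is not plurisubharmonic. We compensate for this by the duality between envelopes and Jensen measures, which goes back to Edwards \cite{Edw} and was applied to weighted classes of entire functions by Khabibullin \cite{Kh}. The Jensen measures that integrate $\phi$ do not change when $\phi$ is multiplied by a positive constant or perturbed by $O(\ell)$. This absorbs the losses in the $\bar\partial$-estimates and leads to a condition that is both necessary and sufficient. The Cauchy transforms of Section~\ref{S5}, and their entire combinations, were used in \cite{BB,HZ}.

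The paper is organized as follows. Section~\ref{S2} deals with Jensen measures. Theorem~\ref{T4} and Corollary~\ref{C5} are proved in Section~\ref{S3}. From then on $n=1$. In Section~\ref{S4} we prove Theorem~\ref{T6} and relate (A) to the envelopes. Theorems~\ref{T1} and \ref{T3} are proved in Section~\ref{S5}, and Theorem~\ref{T2} in Section~\ref{S6}.

\subsection*{Notations} We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of the variables involved, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. The open ball or disc with center $z$ and radius $r$ is $D(z,r)$. We fix a smooth radially non-increasing function $\chi$, equal to $1$ on $D(0,1)$ and to $0$ outside $D(0,2)$, and put $\chi_R(z)=\chi(z/R)$.

\section{Jensen measures and tame functions}\label{S2}

Recall that $|H(z)|\le\|H\|e^{\pi|z|^2/2}$ for $H\in\FF$. If $G\in\EE$ and $\theta>0$, then the function $w\mapsto|G(w)|^2e^{-2\theta\phi(w)+\pi\theta|w-z|^2}$ is plurisubharmonic. Hence
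\begin{equation}\label{mean}
|G(z)|^2e^{-2\theta\phi(z)}\le C(\theta,n)\int_{D(z,1)}|G|^2e^{-2\theta\phi}\,dm .
\end{equation}
Put $\phi_s=\phi-s\ell$. Taking $\theta=1$ we see that
\begin{equation}\label{point}
\|FG\|_s<\infty\quad\Longrightarrow\quad\log|G|\le\phi_s+C .
\end{equation}
The case $G=1$ shows that $\phi/\ell\to\infty$ at infinity. Also, $\phi$ is locally integrable and continuous as a map to $[0,\infty]$.

Fix $b$ with $F(b)\ne0$. Since $\log|F|$ is subharmonic, the mean of $\phi$ over $D(b,R)$ is $O(R^2)$ as $R\to\infty$. Since $\phi\ge0$, the sub-mean inequality gives
\begin{equation}\label{quad}
0\le V(z)\le U(z)\lesssim1+|z|^2 .
\end{equation}

Let $\LL_c$ consist of the functions in $\LL$ that are continuous and bounded below. Every $u\in\LL$ is a decreasing limit of functions in $\LL_c$, namely of mollifications of $\max(u,-j)$. Set
$$
V_s=\sup\{v\in\LL_c:v\le\phi_s\}.
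$$
This function is finite, again by the sub-mean inequality. For $a\in\CC^n$, let $\JJ_a$ be the set of probability measures $\sigma$ on $\CC^n$ such that
$$
\int\phi\,d\sigma<\infty\qquad\text{and}\qquad u(a)\le\int u\,d\sigma,\quad u\in\LL .
$$
By monotone convergence, it suffices to check the last inequality for $u\in\LL_c$. We need the following non-compact form of the theorem of Edwards.

\begin{lemma}\label{Ldual}
For all $a$ and $s$ there is $\sigma\in\JJ_a$ with $\int\phi_s\,d\sigma\le V_s(a)$. In particular, $V_0=V$.
\end{lemma}

\begin{proof}
Choose $c$ so that $\psi=\phi_s+c\ge0$, and put $M=V_s(a)+c\ge0$. On the space $X$ of real continuous functions $h$ with $|h|\lesssim\ell$ define
$$
p(h)=\inf\{tM-v(a):\ t>0,\ v\in\LL_c,\ h\le t\psi-v\}.
$$
Admissible pairs $(t,v)$ exist because $\psi/\ell\to\infty$. If $v\le t\psi$, then $v(a)\le tM$, and so $p(0)=0$. Admissible pairs can be added and multiplied by positive numbers. Hence $p$ is finite and sublinear. By the Hahn--Banach theorem there is a linear functional $\Phi\le p$ on $X$. Taking $v=0$, or letting $t\to0$, we obtain
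$$
\Phi(h)\le tM\quad\text{if }h\le t\psi,\qquad\qquad\Phi(v)\ge v(a)\quad\text{if }v\in\LL_c .
$$
Thus $\Phi$ is positive and $\Phi(1)=1$.

Let $\sigma$ be the measure representing $\Phi$ on compactly supported functions. For $h\in X$ we have $|(1-\chi_R)h|\le t_R\psi$ with $t_R\to0$. Therefore $\Phi(h)=\lim\Phi(\chi_Rh)=\int h\,d\sigma$. Finally, $\int\min(\psi,j)\,d\sigma\le M$ for all $j$, so $\sigma$ has the required properties.

If $s=0$, $u\in\LL$ and $u\le\phi$, then $u(a)\le\int\phi\,d\sigma\le V_0(a)$. Hence $V_0=V$.
\end{proof}

We call a plurisubharmonic function $u$ \emph{tame} if $u\le C(\phi+1)$ for some $C$, and
$$
u(a)\le\int u\,d\sigma\qquad\text{for all }a\in\CC^n,\ \sigma\in\JJ_a .
$$
Tame functions form a convex cone containing $\LL$.

\begin{lemma}\label{Ltame}
{\rm(a)} If $u$ is tame and $u\le\phi_s$, then $u\le V_s$.

{\rm(b)} If $u$ is upper semicontinuous, $u\le V_s$, and $K$ is compact, then there is $v\in\LL_c$ with $v\le\phi_s$ on $\CC^n$ and $u<v+1$ on $K$.

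{\rm(c)} If $u$ is plurisubharmonic and $u\le V+C\ell$ for some $C\ge0$, then $u$ is tame.
\end{lemma}

\begin{proof}
Part (a) follows from Lemma~\ref{Ldual}. In (b), a suitable $v$ exists near each point of $K$, and we take the maximum of finitely many of them.

To prove (c), fix $\sigma\in\JJ_a$ and $A>0$, and take $R>|a|$ with $\log(2+R)>A+1$. By (b) there is $v\in\LL_c$ with $v\le\phi$ such that $u<v+C\ell+1$ on $D(0,R+1)$. The function $w=v+(C+1)\ell-A$ exceeds $u$ for $R\le|z|<R+1$. Hence the function equal to $\max(u,w)$ in $D(0,R+1)$ and to $w$ elsewhere belongs to $\LL$. It follows that
$$
u(a)\le\int\max\bigl(u,\ \phi+(C+1)\ell-A\bigr)\,d\sigma .
$$
Let $A\to\infty$ and use monotone convergence.
\end{proof}

By (a) and (c), \emph{$U=V$ if and only if every plurisubharmonic minorant of $\phi$ is tame.}

\begin{lemma}\label{Lpower}
Let $\beta,c>0$. If $\phi(z)\ge c|z|^\beta-C$ and $U(z)\lesssim1+|z|^\beta$, then $U=V$.
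\end{lemma}

\begin{proof}
Let $u\le\phi$ be plurisubharmonic and let $\sigma\in\JJ_a$. Choose $A$ so that for all $R\ge1$ the function $w_R(z)=AR^\beta\log(|z|/R)$ exceeds $u$ when $2R\le|z|\le3R$. Gluing as above, we get $u(a)\le\int\max(u,w_R)\,d\sigma$ for large $R$. As $R\to\infty$, the integrands tend to $u$. They have a common $\sigma$-integrable majorant $C(1+|z|^\beta)$. By Fatou's lemma, $u$ is tame.
\end{proof}

\begin{lemma}\label{Lclosed}
A function $FG\in\II_F$ lies in $\SSS_F$ if and only if $\log|G|$ is tame. The space $\SSS_F$ is closed and contains $[F]$. If $U=V$, then $\SSS_F=\II_F$.
\end{lemma}

\begin{proof}
We have $\log|G|\le\phi+\log\|FG\|$. This gives the last assertion. Together with Lemma~\ref{Ltame} it gives the first one, and shows that $\log|G|\le V+\log\|FG\|$ for $FG\in\SSS_F$. Convergence of $FG_j$ in $\FF$ implies locally uniform convergence of $G_j$, so $\SSS_F$ is closed. It contains $\PP F$ because $\log|p|\in\LL$ for $p\in\PP$.
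\end{proof}

\section{Proof of Theorem~\ref{T4} and Corollary~\ref{C5}}\label{S3}

We use two classical facts about an arbitrary plurisubharmonic function $\psi$ on $\CC^n$. By H\"ormander's theorem \cite[Theorem 4.4.2]{Hor}, for every $\bar\partial$-closed $(0,1)$-form $g\in L^2(e^{-\psi})$ and every $a\in\CC^n$, the equation $\bar\partial f=g$ has a solution with
\begin{equation}\label{hor}
\int\frac{|f|^2e^{-\psi}}{(1+|z-a|^2)^2}\,dm\lesssim\int|g|^2e^{-\psi}\,dm .
\end{equation}
By the Ohsawa--Takegoshi theorem \cite{OT}, there is a holomorphic function $h$ in $D(a,3)$ with
\begin{equation}\label{ot}
h(a)=e^{\psi(a)/2},\qquad\int_{D(a,3)}|h|^2e^{-\psi}\,dm\lesssim1 .
\end{equation}
Both constants depend only on $n$.

\begin{lemma}\label{Lapprox}
If $\log|G|$ is tame and $\|FG\|_{s+n+2}<\infty$, then $\inf_{p\in\PP}\|FG-Fp\|_s=0$.
\end{lemma}

\begin{proof}
The function $\log|G|+n\ell$ is tame, and by \eqref{point} it does not exceed $\phi_{s+2}+C$. By Lemma~\ref{Ltame}(a),(b), for every $R>1$ there is $v\in\LL_c$ such that
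$$
v\le\phi_{s+2}\ \text{ on }\CC^n,\qquad\log|G|+n\ell\le v+C+1\ \text{ on }D(0,2R).
$$
Apply \eqref{hor} with $\psi=2v$, $a=0$, $g=G\bar\partial\chi_R$. We obtain $f$ such that $p=\chi_RG-f$ is entire and
$$
\|Ff\|_s^2\le\int|f|^2e^{-2v-4\ell}\,dm\lesssim\frac1{R^2}\int_{R<|z|<2R}e^{-2n\ell}\,dm\lesssim\frac1{R^2}.
$$
Since $v\in\LL$, the function $p$ is square integrable against a negative power of $2+|z|$. So $p$ is a polynomial. Finally,
$$
\|FG-Fp\|_s\le\|(1-\chi_R)FG\|_s+\|Ff\|_s\to0,\qquad R\to\infty.\qedhere
$$
\end{proof}

\begin{lemma}\label{Linf}
If $U\ne V$, then for every $N$ the space $\EE F\cap\FF_0$ contains $N$ functions that are linearly independent modulo $\SSS_F$.
\end{lemma}

\begin{proof}
Take a plurisubharmonic $u\le\phi$ that exceeds $V$ somewhere. Replacing $u$ by $\max(u,0)$, we may assume that $u\ge0$. By Lemma~\ref{Ltame}(a), $u$ is not tame. Put $\theta=1/(2N)$.

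Given $a\in\CC^n$, take $h$ from \eqref{ot} with $\psi=2\theta u$. Solve $\bar\partial f=h\,\bar\partial\chi(\cdot-a)$ by \eqref{hor} with the weight $2\theta u+2n\log|z-a|$. The singularity of this weight forces $f(a)=0$. The entire function $G_a=h\chi(\cdot-a)-f$ satisfies
$$
G_a(a)=e^{\theta u(a)},\qquad\int\frac{|G_a|^2e^{-2\theta u}}{(1+|z-a|)^{2n+4}}\,dm\lesssim1 .
$$
Since $u\le\phi$, inequality \eqref{mean} gives
$$
\log|G_a|\le\theta\phi+(n+2)\bigl(\ell+\ell(a)\bigr)+C
$$
with $C$ independent of $a$. As $\phi/\ell\to\infty$, we conclude that $FG_a^k\in\FF_0$ for $1\le k\le N$, and that $\log|G_a|\le\phi+(n+2)\ell(a)+C'$.

Suppose that $\log|G_a|$ is tame for every $a$. Then Lemma~\ref{Ltame}(a) yields
$$
\theta u(a)=\log|G_a(a)|\le V(a)+(n+2)\ell(a)+C',\qquad a\in\CC^n .
$$
By Lemma~\ref{Ltame}(c), $\theta u$ is tame, and hence so is $u$. This is a contradiction.

Thus $FG\notin\SSS_F$ for some $G=G_a$. If $q$ is a non-constant polynomial of one variable, then $|G|\lesssim1+|q(G)|$. Since $V\ge0$, this shows that $Fq(G)\notin\SSS_F$. So $FG,\dots,FG^N$ are independent modulo $\SSS_F$.
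\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
Assume (1), and let $\|FG\|_{s+n+2}<\infty$. By \eqref{point}, $\log|G|\le C(\phi+1)$ for some $C>0$. Then $C^{-1}\log|G|-1$ is a minorant of $\phi$, so $\log|G|$ is tame. Lemma~\ref{Lapprox} gives (2). The implications (2)$\Rightarrow$(3)$\Rightarrow$(4) are clear. Since $[F]\subset\SSS_F$, Lemma~\ref{Linf} gives (4)$\Rightarrow$(1). The last assertion follows from (1)$\Leftrightarrow$(3) and the inclusion $\PP F\subset\II_F\cap\FF_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C5}]
By \eqref{quad}, Lemma~\ref{Lpower} applies with $\beta=2$.
\end{proof}

\section{Division and harmonic measure. Proof of Theorem~\ref{T6}}\label{S4}

For $n>1$, Theorem~\ref{T6} is contained in Lemmas~\ref{Lclosed} and \ref{Lapprox}. From now on $n=1$.

Let $Q\in\FF$ and $Q(\lambda)=0$. The sub-mean inequality and the Schwarz lemma, applied to $Q(z)e^{-\pi\bar\lambda z+\pi|\lambda|^2/2}$, give
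\begin{equation}\label{schwarz}
|Q(z)|^2e^{-\pi|z|^2}\lesssim|z-\lambda|^2\int_{D(\lambda,3)}|Q|^2\,d\nu,\qquad|z-\lambda|\le1 .
\end{equation}
Consequently,
\begin{equation}\label{div}
\Bigl\|\frac Q{\cdot-\lambda}\Bigr\|^2\lesssim\int_\CC\frac{|Q(z)|^2}{1+|z-\lambda|^2}\,d\nu(z).
\end{equation}
Note also that if $FG\in\SSS_F$ and $G(\lambda)=0$, then $FG/(\cdot-\lambda)\in\SSS_F$, because $V\ge0$. Finally, for every finite positive measure $\mu$ on $\CC$,
\begin{equation}\label{avg}
\frac1{R^2}\int_{D(0,R)}\int_\CC\frac{|z|\,d\mu(z)}{|z-\lambda|}\,dm(\lambda)\lesssim\int_\CC\min\Bigl(1,\frac{|z|}R\Bigr)\,d\mu(z)\to0
\end{equation}
as $R\to\infty$.

\begin{proof}[Proof of Theorem~\ref{T6} for $n=1$]
Let $\mathcal M_k$ be the set of $H=FG\in\SSS_F$ such that $\|H\|_k<\infty$ and $G$ has infinitely many zeros. Let $H\in\mathcal M_k$, $k\ge1$, and let $\lambda\to\infty$ along the zeros of $G$. Then $\lambda H/(\lambda-z)\in\mathcal M_{k+1}$. By \eqref{div} with $Q=zH$,
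$$
\Bigl\|\frac{\lambda H}{\lambda-z}-H\Bigr\|=\Bigl\|\frac{zH}{\lambda-z}\Bigr\|\to0 .
$$
Hence $\mathcal M_1$ lies in the closure of $\mathcal M_3$, and $\mathcal M_3\subset[F]$ by Lemma~\ref{Lapprox}.

Now let $FG\in\SSS_F$ and $\|FG\|_1<\infty$. By Picard's theorem, either $G$ is a polynomial or $F(G+c)\in\mathcal M_1$ for some constant $c$. In both cases $FG\in[F]$.

Suppose that $\SSS_F\ominus[F]$ contains an orthonormal pair $H_1,H_2$. Given $\lambda$ with $F(\lambda)\ne0$, choose a unit vector $Q$ in their span with $Q(\lambda)=0$. By what we have just proved, $Q/(\cdot-\lambda)\in[F]$. Therefore
$$
1=\Bigl\langle Q+\frac{\lambda Q}{\cdot-\lambda},Q\Bigr\rangle\le\int_\CC\frac{|z|}{|z-\lambda|}\bigl(|H_1|^2+|H_2|^2\bigr)\,d\nu(z).
$$
This holds for almost every $\lambda$, contrary to \eqref{avg}.
\end{proof}

\begin{lemma}\label{Lreg}
The function $V$ is continuous on $\CC$ and harmonic on the open set $\{V<\phi\}$. Moreover, $V/\ell\to\infty$ at infinity.
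\end{lemma}

\begin{proof}
This is the usual argument for obstacle problems. The family $\mathcal V=\{v\in\LL_c:v\le\phi\}$ is closed under taking maxima. By the Lindel\"of property, it contains a sequence increasing to $V$.

Let $D=D(c,r)$ and $v\in\mathcal V$, and let $P_Dv$ be the Poisson integral of $v$ in $D$. The subharmonic function
$$
v_1(z)=P_Dv(z)-\frac\pi2\bigl(r^2-|z-c|^2\bigr)
$$
equals $v$ on $\partial D$. Since $v_1-\phi$ is subharmonic, $v_1\le\phi$ in $D$. So replacing $v$ by $\max(v,v_1)$ in $D$ we stay in $\mathcal V$, and hence $v(c)\le P_Dv(c)\le V(c)+\pi r^2/2$. Averaging in $r$ and letting $v$ increase to $V$, we get
$$
V(c)\le\frac1{\pi r^2}\int_{D(c,r)}V\,dm\le V(c)+\frac\pi2r^2 .
$$
Thus $V$ is continuous and subharmonic.

If $\max_{\overline D}V<\min_{\overline D}\phi$, then we stay in $\mathcal V$ on replacing $v$ by $P_Dv$ in $D$. Hence $V\ge P_DV$, and $V$ is harmonic in $D$. Finally, for every $j>0$ there is $C_j$ with $j\ell-C_j\in\mathcal V$.
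\end{proof}

\begin{lemma}\label{LA}
Condition {\rm(A)} holds if and only if $U\ne V$.
\end{lemma}

\begin{proof}
For a domain $\Omega\ni a$ write $\omega_R=\omega(a,\cdot,\Omega\cap D(0,R))$. The restrictions of $\omega_R$ to $\partial\Omega\cap D(0,R)$ increase to $\sigma=\omega(a,\cdot,\Omega)$.

Assume (A). By (A1), $\sigma$ is a probability measure, and for non-negative $v\in\LL_c$ we have
$$
v(a)\le\int v\,d\omega_R\le\int v\,d\sigma+o(1),\qquad R\to\infty .
$$
With (A2) this gives $\sigma\in\JJ_a$. Since $k(a)>0=\int k\,d\sigma$, the minorant $k$ of $\phi$ is not tame. Hence $U\ne V$.

Conversely, let $u\le\phi$ be subharmonic with $u(a)>V(a)$. Let $\Omega$ be the component of $\{V<\phi\}$ containing $a$. Then $V=\phi$ on $\partial\Omega$, and Lemma~\ref{Lreg} gives
$$
V(a)=\int V\,d\omega_R\ge\int_{\partial\Omega\cap D(0,R)}\phi\,d\omega_R+\omega_R\bigl(\partial D(0,R)\bigr)\min_{|z|=R}V(z).
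$$
Both terms on the right are non-negative, and $V/\ell\to\infty$. This yields (A1) and (A2). The function equal to $\max(u-V,0)$ in $\Omega$ and to $0$ elsewhere satisfies (A3).
\end{proof}

\section{Proof of Theorems~\ref{T1} and \ref{T3}}\label{S5}

Put $\II_F^1=\{Q\in\II_F:\|Q\|_1<\infty\}$. Fix $H=FG\in\II_F$ with $\|H\|=1$. Then $d\mu=|H|^2d\nu$ is a probability measure whose density with respect to $m$ is at most $1$. For $Q\in\FF$ set
$$
\CCC_Q(z)=\int_\CC\frac{Q(w)\overline{H(w)}}{z-w}\,d\nu(w).
$$
The function $Q\overline He^{-\pi|w|^2}$ is integrable and bounded. Hence $\CCC_Q$ is continuous and tends to zero at infinity. Also, $\bar\partial\CCC_Q=\pi Q\overline He^{-\pi|z|^2}$. Since $z\CCC_H(z)-1=\int w(z-w)^{-1}d\mu(w)$, relation \eqref{avg} shows that
\begin{equation}\label{low}
|z\CCC_H(z)|\ge1/2\qquad\text{outside a set $Y$ of zero area density.}
\end{equation}

\begin{lemma}\label{LB}
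The following statements are equivalent:
\begin{itemize}
\item[(i)] $H\perp\II_F^1$;
\item[(ii)] $G_1\CCC_H=G\,\CCC_Q$ for every $Q=FG_1\in\II_F$;
\item[(iii)] $H$ satisfies {\rm(B1)} and {\rm(B2)}.
\end{itemize}
\end{lemma}

\begin{proof}
(i)$\Rightarrow$(ii). For every $z$, the function
$$
w\mapsto F(w)\,\frac{G_1(z)G(w)-G(z)G_1(w)}{z-w}
$$
lies in $\II_F^1$. Its scalar product with $H$ is $G_1(z)\CCC_H(z)-G(z)\CCC_Q(z)$.

(ii)$\Rightarrow$(i). Let $Q\in\II_F^1$. Applying (ii) to $Q$ and to $zQ$, we get $z\CCC_Q=\CCC_{zQ}$. On the other hand, $z\CCC_Q-\CCC_{zQ}=\langle Q,H\rangle$.

(i)$\Rightarrow$(iii). Condition (B2) says that $H$ is orthogonal to the functions $H/(\cdot-\lambda)^j$, and these lie in $\II_F^1$. To prove (B1), let $g\in\EE$ and $gH\in\FF$. Then $g$ has order at most $2$. By (ii), $g\CCC_H=\CCC_{gH}$. So by \eqref{low}, $(g-g(0))/z$ is bounded outside $Y$. An entire function of finite order that is bounded outside a set of zero area density is constant \cite[Lemma 2.1]{BB}. Thus $g$ is a polynomial of degree at most one. By (i), $H\notin\II_F^1$, so $g$ is constant.

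(iii)$\Rightarrow$(ii). Let $\lambda$ be a zero of $G$ of multiplicity $r$. We have
$$
\frac1{z-w}=-\sum_{j=1}^r\frac{(z-\lambda)^{j-1}}{(w-\lambda)^j}+\frac{(z-\lambda)^r}{(w-\lambda)^r(z-w)} ,
$$
and (B2) gives $\CCC_H(z)=(z-\lambda)^r\CCC_{H/(\cdot-\lambda)^r}(z)$. Hence the function
$$
T=\frac{G_1}G\,\CCC_H-\CCC_Q
$$
is locally bounded. It satisfies $\bar\partial T=0$ off the zeros of $G$, so it is entire. Since $TH=Q\CCC_H-H\CCC_Q\in L^2(\nu)$, condition (B1) shows that $T$ is constant.

Suppose that $T\ne0$. As $\CCC_Q\to0$ at infinity, we get
\begin{equation}\label{dom}
|H(z)|\lesssim|Q(z)\CCC_H(z)|\qquad\text{for large }|z|.
\end{equation}
Put $t(R)=\mu\{|w|>R\}$. The Cauchy transform of a measure of mass $t$ and density at most $1$ is bounded by $2\sqrt{\pi t}$. Therefore
\begin{equation}\label{tail}
|\CCC_H(z)|^2\lesssim R^{-2}+t(R/2),\qquad|z|\ge R .
\end{equation}
Integrating the square of \eqref{dom} over $\{|z|>R\}$ against $\nu$, we obtain
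$$
R^2t(R)\le o(1)\bigl(1+(R/2)^2\,t(R/2)\bigr),\qquad R\to\infty .
$$
Hence $R^2t(R)$ is bounded. Now \eqref{tail} gives $|\CCC_H(z)|\lesssim1/|z|$, and \eqref{dom} gives $zH\in\FF$. This contradicts (B1). So $T=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
If (A) holds, then $d(F)=\infty$ by Lemmas~\ref{LA} and \ref{Linf}. If (A) fails, then $U=V$ and $\SSS_F=\II_F$. By Theorem~\ref{T6}, $d(F)\le1$ and $[F]$ is the closure of $\II_F^1$. By Lemma~\ref{LB}, the non-zero elements of $\II_F\ominus[F]$ are exactly the functions $H$ in condition (B).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $H=FG$ be as in (B), with $\|H\|=1$. We first show that the zeros of $G$ have zero area density. Let $N$ be the number of zeros $\lambda$ of $G$ with $R\le|\lambda|\le2R$, counted with multiplicities. Suppose that $N\ge cR^2$, $c>0$, along a sequence $R\to\infty$. By (B2), $\int w(w-\lambda)^{-1}d\mu(w)=1$ for each such $\lambda$. Hence
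\begin{equation}\label{sum}
1\le\frac1N\sum_\lambda\int_\CC\frac{|w|}{|w-\lambda|}\,d\mu(w).
\end{equation}
Let $A=\{R/2\le|w|\le4R\}$, and let $A'$ be the part of $A$ where the density of $\mu$ is at least $R^{-3}$. Outside $A$ the integrands are $\lesssim\min(1,|w|/R)$, so this region contributes $o(1)$ to \eqref{sum}. The set $A\setminus A'$ contributes $O(R^{-1})$. By \eqref{schwarz}, the discs $D(\lambda,R^{-1/2})$ contribute $O(R^{-1/2})$.

Let $w\in A'$. Jensen's formula for $H(z)e^{-\pi\bar wz+\pi|w|^2/2}$ shows that $H$ has $O(r^2+\log R)$ zeros in $D(w,r)$. Therefore
$$
\sum_{|w-\lambda|\ge R^{-1/2}}\frac1{|w-\lambda|}\lesssim R+\int_{R^{-1/2}}^{6R}\frac{r^2+\log R}{r^2}\,dr\lesssim R .
$$
So the remaining part of \eqref{sum} is $\lesssim R^2\mu(A)/N=o(1)$. This contradiction shows that $G$ has $o(R^2)$ zeros in $D(0,R)$.

Next, Lemma~\ref{LB}(ii) with $Q=F$ gives $\CCC_H=G\,\CCC_F$. By \eqref{low}, $|zG(z)|\gtrsim1$ outside $Y$. Consider the subharmonic functions $g_R(z)=R^{-2}\log|G(Rz)|$. By \eqref{quad}, $g_R(z)\le C(R^{-2}+|z|^2)$. By the lower bound for $G$ and the compactness theorem \cite[Theorem 3.2.12]{Hor2}, every sequence $R\to\infty$ has a subsequence along which $g_R$ converges in $L^1_{\rm loc}$ to a subharmonic function $g$ with $0\le g(z)\le C|z|^2$. By the first part of the proof, $g$ is harmonic. Hence $g=0$. The Hartogs lemma now gives $\limsup_{R\to\infty}\max_{|z|\le1}g_R(z)\le0$, that is, $G$ has zero type.

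By (B1), the zeros of $H$ together with one more point form a uniqueness set for $\FF$. With Theorem~\ref{T1}, this proves the last assertion.
\end{proof}

In particular, (B) is impossible if $F$ has type less than $\pi/2$. Indeed, $H$ would then have type less than $\pi/2$, and $zH$ would belong to $\FF$.

\section{Proof of Theorem~\ref{T2}}\label{S6}

We place the zeros of $G$ in discs so small that the value of $p/G$ at infinity depends continuously on $pF\in\FF$. A similar effect for bounded analytic functions was studied by Zalcman \cite{Zal}.
\smallskip

{\bf Step 1: Construction of $H$.} Choose $\ve\in(0,1/8]$ so that $\beta=2-3\ve>\alpha$. For $k\ge k_0$, where $k_0$ is large, put
$$
R_k=2^{k/\ve},\qquad\rho_k=4^{-k}R_k=R_k^{1-2\ve},\qquad T_k=\{t\in\CC:(t/R_k)^{2^k}=1\}.
$$
Distinct points of $T_k$ are at least $2^{k+2}\rho_k$ apart, and all the discs $D(t,4\rho_k)$, $t\in T_k$, $k\ge k_0$, are disjoint. Define
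$$
W(z)=\sum_{k\ge k_0}\sum_{t\in T_k}\frac{4^{-k}\rho_k^2}{(\rho_k^2+|z-t|^2)^2}.
$$
Then $W\in L^1(m)$, $(1+|z|)^{-4}\lesssim W(z)\lesssim1$, and
\begin{equation}\label{W}
W\gtrsim4^{-k}\rho_k^{-2}\qquad\text{on }D(t,4\rho_k),\ t\in T_k .
\end{equation}
Termwise differentiation gives $|\nabla W|\lesssim W/\rho_{k_0}$ and $|\Delta W|\lesssim W/\rho_{k_0}^2$ with absolute constants. So for large $k_0$ the function $\psi=\frac\pi2|z|^2+\frac12\log W$ satisfies $\Delta\psi\asymp1$.

For every $\psi$ with $\Delta\psi\asymp1$ there is an entire function $H$ with a uniformly separated zero set $\Lambda$ such that $\dist(z,\Lambda)$ is bounded and $|H(z)|\asymp e^{\psi(z)}\dist(z,\Lambda)$; see \cite[Section 2.4]{MMO}. In our case
\begin{equation}\label{H}
|H(z)|^2e^{-\pi|z|^2}\asymp W(z)\dist(z,\Lambda)^2 .
\end{equation}
In particular, $H\in\FF$.
\medskip

{\bf Step 2: Construction of $G$ and $F$.} There are $k_1\ge k_0$ and integers $a_k\asymp\rho_k^2$ such that each disc $D(t,\rho_k)$, $t\in T_k$, $k\ge k_1$, contains at least $a_k$ points of $\Lambda$. From now on $k\ge k_1$. Choose exactly $a_k$ points in each of these discs, call the resulting set $\Gamma$, and put
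$$
G(z)=\prod_{\lambda\in\Gamma}\Bigl(1-\frac z\lambda\Bigr)e^{z/\lambda},\qquad F=\frac HG .
$$
Since $2^ka_k\asymp R_k^\beta$, the counting function of $\Gamma$ is $O(r^\beta)$. As $1<\beta<2$, the product converges and $\log|G(z)|\lesssim1+|z|^\beta$. Let $E$ be the complement of the union of the discs $D(t,2\rho_k)$.

\begin{claim}\label{CG}
For some $c,C>0$ we have $\log|G(z)|\ge c|z|^\beta-C$ on $E$.
\end{claim}

\begin{proof}
Let $z\in E$ be large. Moving each $\lambda\in\Gamma$ to the center of its disc turns $G$ into
$$
G_0(z)=\prod_k\bigl(1-(z/R_k)^{2^k}\bigr)^{a_k}.
$$
The factors with $R_k\le|z|/2$ have modulus at least $1$, and the last of them contributes $\gtrsim2^ka_k\asymp|z|^\beta$ to $\log|G_0(z)|$. The factors with $R_k\ge2|z|$ contribute $O(1)$ in total. At most one factor remains. For it we use the estimate
$$
|1-\zeta^J|\gtrsim\min\Bigl(1,\ J\min_{\eta^J=1}|\zeta-\eta|\Bigr),
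$$
which gives $|1-(z/R_k)^{2^k}|\gtrsim2^{-k}$. So this factor contributes at least $-Cka_k=o(|z|^\beta)$. Thus $\log|G_0(z)|\gtrsim|z|^\beta$.

The gradient of $\log|1-z/\lambda|+\re(z/\lambda)$ with respect to $\lambda$ has modulus $|z|^2|\lambda|^{-2}|z-\lambda|^{-1}$. All points of $T_k$ are at distance at least $2\rho_k$ from $z$, and all but one are at distance at least $2^{k+1}\rho_k$. Considering the cases $|z|\le2R_k$ and $|z|>2R_k$, we get $\rho_k\sum_{t\in T_k}|z-t|^{-1}\lesssim R_k/(R_k+|z|)$. Therefore
$$
\Bigl|\log\Bigl|\frac{G(z)}{G_0(z)}\Bigr|\Bigr|\lesssim\sum_k\frac{a_k|z|^2}{R_k(R_k+|z|)}\lesssim|z|^{2-4\ve}=o(|z|^\beta).\qedhere
$$
\end{proof}

By \eqref{H} and Claim~\ref{CG}, on $E$ we have
\begin{equation}\label{phi}
\phi(z)\ge c|z|^\beta-C .
\end{equation}
In $D(t,2\rho_k)$ the function $\phi(z)-\frac\pi2|z-t|^2$ is superharmonic, and $\rho_k^2=o(R_k^\beta)$. By the minimum principle, \eqref{phi} holds on the whole plane with other constants. Hence $hF\in\FF$ for all entire $h$ of order at most $\alpha$. We multiply $H$ by a constant so that $\|F\|=1$.
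\medskip

{\bf Step 3: The defect is at most one.} Fix $\delta\in(0,1)$ so small that the discs $D(\lambda,3\delta)$, $\lambda\in\Lambda$, are disjoint. By \eqref{H} and the upper bound for $G$, we have $\phi(z)\lesssim1+|z|^\beta$ whenever $\dist(z,\Lambda)\ge\delta$. By the maximum principle, $U(z)\lesssim1+|z|^\beta$ everywhere. Lemma~\ref{Lpower} and \eqref{phi} give $U=V$. Hence $\SSS_F=\II_F$, and $d(F)\le1$ by Theorem~\ref{T6}.
\medskip

{\bf Step 4: The defect is not zero.}

\begin{claim}\label{Cp}
For all polynomials $p$ we have $|p(0)|\lesssim\|pF-H\|$.
\end{claim}

\begin{proof}
Put $f=p/G-1$, so that $fH=pF-H$. By Claim~\ref{CG}, $p/G$ tends to zero on the circles $|z|=2R_k$. Since $G(0)=1$, the residue theorem gives
$$
p(0)=-\frac1{2\pi i}\sum_k\sum_{t\in T_k}I_t,\qquad I_t=\int_{|z-t|=2\rho_k}\frac{p(z)\,dz}{G(z)\,z}=\int_{|z-t|=2\rho_k}\frac{f(z)\,dz}z .
$$
For $t\in T_k$ let
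$$
A_t=\{2\rho_k<|z-t|<3\rho_k\},\qquad b_t^2=\int_{D(t,4\rho_k)}|pF-H|^2\,d\nu .
$$
The function $f$ is holomorphic for $\rho_k<|z-t|<4\rho_k$. So if $\lambda\in\Lambda$ and $D(\lambda,\delta)$ meets $A_t$, then the integral of $|f|^2$ over $D(\lambda,\delta)$ does not exceed its integral over $D(\lambda,2\delta)\setminus D(\lambda,\delta)$. Hence \eqref{W} and \eqref{H} give
$$
\int_{A_t}|f|^2\,dm\lesssim4^k\rho_k^2\,b_t^2 .
$$
The radius of the circle in $I_t$ can be replaced by any number in $(2\rho_k,3\rho_k)$. Averaging over the radius, we get
$$
|I_t|\lesssim\frac1{\rho_kR_k}\int_{A_t}|f|\,dm\lesssim\frac{2^k\rho_k}{R_k}\,b_t=2^{-k}b_t .
$$
Since $T_k$ has $2^k$ points, the Cauchy--Schwarz inequality yields
$$
|p(0)|^2\lesssim\Bigl(\sum_k2^{-k}\Bigr)\sum_k\sum_{t\in T_k}b_t^2\lesssim\|pF-H\|^2.\qedhere
$$
\end{proof}

Suppose that $p_jF\to H$ in $\FF$ for some polynomials $p_j$. Then $p_j(0)\to G(0)=1$, while Claim~\ref{Cp} gives $p_j(0)\to0$. Thus $H\in\II_F\setminus[F]$, and $d(F)=1$.\qed

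\end{document}
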